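\documentclass[10pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newenvironment{paragr}[1][]{\refstepcounter{subsection}\par\medskip\noindent\textbf{\thesubsection. #1}}{\par}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\inv}{inv}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Fm}{\mathbb{F}_{q^m}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\oc}{\mathcal{O}}
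\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\ago}{\mathfrak{a}}
\newcommand{\cgo}{\mathfrak{c}}
\newcommand{\ggo}{\mathfrak{g}}
\newcommand{\hgo}{\mathfrak{h}}
\newcommand{\tgo}{\mathfrak{t}}
\newcommand{\Ab}{\mathsf{B}}
\newcommand{\pH}{{}^{\mathrm p}\mathcal{H}}
\newcommand{\el}{\mathrm{ell}}
\newcommand{\eps}{\varepsilon}

\title{The weighted fundamental lemma\\ at parahoric level, degree by degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We lift Arthur's weighted fundamental lemma, for the Lie algebras of unramified groups over $\Fq((\eps))$, to the cohomology of truncated affine Springer fibers. The identity holds in each degree and term by term. It takes the form of an induction formula, up to semisimplification, for the action of the affine Weyl group and of Frobenius. No purity is assumed. Taking traces gives a weighted fundamental lemma for all parahoric subalgebras and all Deligne--Lusztig functions.
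\end{abstract}

\tableofcontents

\section{Introduction}

\begin{paragr}
The purpose of this article is to strengthen the \emph{weighted fundamental lemma} in two ways: we prove it in each cohomological degree separately, and at every parahoric level. The lemma was conjectured by Arthur \cite[Conjecture 5.1]{A}. Chaudouard and Laumon \cite{CL1,CL2} proved its variant for Lie algebras over $\Fq((\eps))$ when the group and the endoscopic group are split. Halleck-Dub\'e \cite{HD} has recently treated all unramified groups, as well as the non-standard variant. Gratien and Pig\'e \cite{GP} have given another proof of the underlying global identities.
\end{paragr}

\begin{paragr}
In these works the cohomological statements are global. The local result is an equality of numbers, for a single test function. Local cohomological statements were obtained by Goresky, Kottwitz and MacPherson \cite{GKM} for the ordinary lemma, and by Chaudouard and Laumon \cite{CL0} for the weighted one. Both concern unramified elements and rest on a purity hypothesis, which is known for equivalued elements. At parahoric level and without weights, Kazhdan and Varshavsky \cite{KV} proved the fundamental lemma for Deligne--Lusztig functions, and Yun \cite{Y2} proved a global cohomological counterpart over the elliptic locus.

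Our results apply to every regular semisimple element. They are limited to equal characteristic. Like the theorem of Ng\^o \cite{N} from which they are derived, the cohomological identities hold after semisimplification.
\end{paragr}

\begin{paragr}
We do not use the support theorem of \cite{CL2}. Instead we realize a truncated Hitchin fiber as a limit of elliptic fibers, in a family without vanishing cycles. The parameter of the family is a sum of residues of the Higgs field. Crawley-Boevey and Van den Bergh \cite{CV} used the moment map of a quiver in the same way. The auxiliary places, which \cite{CL2} removes by Arthur's splitting formulas, are removed here by the vanishing cycles of a quadratic form. This is modelled on a construction of Maulik and Shen \cite{MS}.
\end{paragr}

\begin{paragr}[The weighted fundamental lemma at parahoric level.] --- \label{S:statement}
Let $k$ be an algebraic closure of $\Fq$, of characteristic $p$. Put $\oc=k[[\eps]]$ and $F=k((\eps))$. Let $\tau$ be the Frobenius automorphism, with fixed rings $\oc_0$ and $F_0$. Let $G$ be a connected reductive group over $\Fq$, let $T$ be a maximal torus of a rational Borel subgroup, and let $W=W^G$ be the Weyl group. Dividing by the split centre, we assume that the centre of $G$ is anisotropic. We also assume that
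\[
\text{$p$ exceeds twice the Coxeter number of $G$ and is prime to the order of $\tau$ on $X_*(T)$.}
\]
The first condition is imposed for the results we quote; our own arguments only need $p\nmid|W|$ in its place. In the split situation of \cite{CL2}, the quoted results are stated there for $p\nmid|W|$, and that hypothesis then suffices.

Let $M\supset T$ be a standard Levi subgroup over $\Fq$, and $A$ its maximal split central torus. Dual groups are taken over $\Ql\simeq\mathbb{C}$. Let $Z$ be the identity component of $Z_{\widehat M}^\tau$. An unramified endoscopic datum of $M$ is given by $s\in\widehat T$ and $\tau'\in W^M\tau$, where $\tau'$ fixes $s$ and preserves the set of positive roots $\alpha$ of $M$ with $s(\alpha^\vee)=1$. These roots and the Frobenius $\tau'$ define the group $M'$. We assume that the datum is elliptic, that is, $A$ is also the maximal split central torus of $M'$.

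For $\kappa\in sZ$, let $G_\kappa$ be the group with maximal torus $T$, roots $\{\alpha\mid\kappa(\alpha^\vee)=1\}$ and Frobenius $\tau'$. It has $M'$ as a Levi subgroup. We call $\kappa$ \emph{elliptic} if the centre of $G_\kappa$ is anisotropic. Only finitely many $\kappa$ are elliptic. Put
\[
\iota(G,G_\kappa)=|Z\cap Z_{\widehat G}|\cdot|Z\cap Z_{\widehat G_\kappa}|^{-1},
\]
which is $0$ unless $\kappa$ is elliptic. We have $Z^\tau_{\widehat M}=ZZ^\tau_{\widehat G}$, and likewise for $M'\subset G_\kappa$. So $\iota(G,G_\kappa)$ is Arthur's coefficient $|Z^{\tau'}_{\widehat M'}/Z^\tau_{\widehat M}|\,|Z^{\tau'}_{\widehat G_\kappa}/Z^\tau_{\widehat G}|^{-1}$.

Let $I\subset G(\oc)$ be the standard Iwahori subgroup. Put $\widetilde W=X_*(T)\rtimes W$, where $\lambda$ stands for $\eps^\lambda$. A point $x$ of the closed alcove of $I$ defines a parahoric subgroup $G_x$, with Lie algebra $\ggo_x$, reductive quotient $\bar G_x$ and Weyl group $W_x\subset\widetilde W$. A \emph{Deligne--Lusztig datum} is a triple $\delta=(x,\sigma,\varphi)$, where $x$ is fixed by $\tau$, $\sigma\in W_x\tau$, and $\varphi$ is a function on $\tgo(k)^\sigma$. For $Y\in\ggo_x^\tau$, the variety of Borel subalgebras of $\bar\ggo_x$ containing the reduction of $Y$ is a disjoint union of pieces $\mathcal{B}_{Y,t}$ indexed by $t\in\tgo(k)$. Using Springer's action, put
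\[
f_\delta(Y)=\sum_{t\in\tgo(k)^\sigma}\varphi(t)\,\tr\big(\sigma^{-1},H^\bullet(\mathcal{B}_{Y,t})\big),
\]
and extend $f_\delta$ by zero to $\ggo(F_0)$. For $\varphi=1$, the average of $f_\delta$ over $\sigma\in W_x\tau$ is the characteristic function of $\ggo_x^\tau$.

Write $\cgo_G=\tgo/\!/W^G$, and let $D^G$ be the discriminant. Fix $b\in\cgo_{M'}(\oc_0)$ with $D^G(b)\neq0$. Let $\gamma\in\mathfrak{m}(\oc_0)$ be its image under a Kostant section of $M$, and let $J$ be the centralizer of $\gamma$. Put
\[
J^{G,s}_M(b,\delta)=|D^G(b)|^{1/2}\int_{(J(F)\backslash G(F))^\tau}\langle s,\inv(g)\rangle\,f_\delta(\Ad(g^{-1})\gamma)\,v^G_M(gx)\,dg .
\]
Here $v_M^G(gx)$ is Arthur's weight based at $x$; see Section~\ref{sec:notation} for the details. As in \cite[\S\S18--19]{CL2}, this is the sum of the weighted orbital integrals against the transfer factors of $M$, normalized by the Kostant section.

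We define the transfer of $\delta$ to $G_\kappa$ as the formal sum
\begin{equation}\label{eq:transfer}
\delta^\kappa=\sum_u\kappa(\lambda_u)\,(0,\sigma_u,\varphi\circ u).
\end{equation}
Here $u$ runs over those representatives of $W/W^{G_\kappa}$ for which $u^{-1}\sigma u=\lambda_u\sigma_u$ with $\lambda_u\in X_*(T)$ and $\sigma_u\in W^{G_\kappa}\tau'$. Since $\lambda_u$ lies in the coroot lattice, $\delta^\kappa$ depends only on $\kappa$ modulo $Z_{\widehat G}$. Let $H$ be an elliptic $G_\kappa$, or a group obtained by iterating this construction. For a datum $\delta$ of $H$ with $x=0$, Arthur's recursion defines
\begin{equation}\label{eq:recursion}
S^H_{M'}(b,\delta)=J^{H,1}_{M'}(b,\delta)-\sum_{1\neq\kappa\in Z/(Z\cap Z_{\widehat H})}\iota(H,H_\kappa)\,S^{H_\kappa}_{M'}(b,\delta^\kappa).
\end{equation}

\begin{theorem}\label{thm:num}
For every Deligne--Lusztig datum $\delta$ of $G$,
\[
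J^{G,s}_M(b,\delta)=\sum_{\kappa\in sZ/(Z\cap Z_{\widehat G})}\iota(G,G_\kappa)\,S^{G_\kappa}_{M'}(b,\delta^\kappa).
\]
\end{theorem}

Take $x=0$ and $\varphi=1$, and average over $\sigma$. All the functions become unit functions, and we recover the main theorem of \cite{CL2} and its extension in \cite{HD}.
\end{paragr}

\begin{paragr}[The cohomological theorem.] ---
Let $X=\{gI\mid\Ad(g^{-1})\gamma\in\Lie I\}$ be the affine Springer fiber. Let $\Xc=[\Lambda A\backslash X]$, where $\Lambda\subset J(F)$ is the lattice of \S\ref{S:torus}. The weight $v^G_M(gx)$ is the volume of a polytope $\Pi(gx)$ in a real vector space $\ago$. For $\xi\in\ago$, the condition $\xi\in\Pi(gx)$ defines an open substack $\Xc^{x,\xi}$, the \emph{truncated affine Springer fiber}. The left side of Theorem~\ref{thm:num} is a Frobenius trace on the $s$-part $H_c^\bullet(\Xc^{x,\xi})_s$.

Neither $J(F)$ nor $\widetilde W$ preserves the truncation, so we use a space on which both act. Let $R_+$ be the augmentation ideal of $R=H^\bullet(\mathrm{B}A)$, and put
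\[
\HH^\bullet=H^\bullet_c(\Xc)_s\big/R_+^n\,H^\bullet_c(\Xc)_s\qquad(n\gg0).
\]
This space is finite-dimensional and independent of $n$ (Proposition~\ref{prop:HN}). It is the sum of its generalized eigenspaces $\HH^\bullet_\kappa$ under $J(F)$, for $\kappa\in sZ$. We write $\St^\bullet(H)$ for the space $\HH^\bullet_1$ obtained when $(G,M,s)$ is replaced by $(H,M',1)$.

Put $\Wc^G=\widetilde W\rtimes\tau^{\mathbb{Z}}$. It contains $\Wc^{G_\kappa}=X_*(T)\rtimes(W^{G_\kappa}\rtimes\tau'^{\mathbb{Z}})$, to which we extend the character $\kappa$ trivially on the second factor. A \emph{$\Wc^G$-module} is a finite-dimensional representation of $\Wc^G$ with a compatible grading by the $\Wc^G$-set $\tgo(k)$. The sign $\sim$ means that two modules have isomorphic semisimplifications. Each $\HH^i_\kappa$ is a $\Wc^G$-module (\S\ref{S:springer}).

\begin{theorem}\label{thm:coh}
Let $i$ be an integer.
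\begin{enumerate}
\item For $(x,\xi)$ generic, the natural map $H^i_c(\Xc^{x,\xi})_s\to\bigoplus_{\kappa\in sZ}\HH^i_\kappa$ is bijective. Only elliptic $\kappa$ contribute to the sum.
\item For $\kappa$ elliptic and $r_\kappa=\frac12\val\big(D^G(b)/D^{G_\kappa}(b)\big)$,
\[
\HH^i_\kappa\ \sim\ \Ind_{\Wc^{G_\kappa}}^{\Wc^G}\big(\kappa^{-1}\otimes\St^{i-2r_\kappa}(G_\kappa)\big)(-r_\kappa).
\]
Moreover $X_*(T)$ acts unipotently on $\St^\bullet(G_\kappa)$.
\end{enumerate}
\end{theorem}

Thus each term on the right of Arthur's identity comes from a direct summand of the cohomology on the left. Let $\Xc^\xi_{\mathrm{Gr}}$ be the analogue of $\Xc^{0,\xi}$ in the affine Grassmannian. Taking $W$-invariants gives, for every $i$, the identity of Frobenius modules
\[
H^i_c(\Xc^\xi_{\mathrm{Gr}})_s\ \sim\bigoplus_{\kappa\in sZ\text{ elliptic}}\St^{i-2r_\kappa}(G_\kappa)^{W^{G_\kappa}}(-r_\kappa).
\]
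The weighted fundamental lemma is the alternating sum of the traces of these identities. The non-standard variant also holds in each degree (Theorem~\ref{thm:ns}).
\end{paragr}

\begin{paragr}[Description of the article.] ---
Sections~\ref{sec:notation} and~\ref{sec:local} are local. Section~\ref{sec:hitchin} sets up the global situation and states the global results that we quote. Section~\ref{sec:residue} constructs a functor $\Phi$ from complexes on the elliptic locus to graded vector spaces, and proves the smoothness statement on which the argument rests. We apply $\Phi$ to Ng\^o's theorem in Section~\ref{sec:iwahori}. We compute its value in Sections~\ref{sec:fiber} and~\ref{sec:end}, which proves Theorem~\ref{thm:coh}. Section~\ref{sec:trace} deduces Theorem~\ref{thm:num}.
\end{paragr}

\section{Notation}\label{sec:notation}

\begin{paragr}
Cohomology is taken over $k$, with coefficients in $\Ql$. For a stack locally of finite type, $H^\bullet_c$ is the colimit over quasi-compact open substacks. We neglect nilpotents and universal homeomorphisms. An automorphism acts on cohomology by pull-back along its inverse. So does $\tau$, and thus $\tau^{-1}$ is the geometric Frobenius. Connected groups act trivially on cohomology. Traces on graded spaces are alternating, and $\langle n\rangle$ stands for $[-2n](-n)$.
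\end{paragr}

\begin{paragr}[The torus $J$.] --- \label{S:torus}
Let $\XX$ be the lattice dual to $X^*(M)^\tau$. Then $Z=\Hom(\XX,\Ql^\times)$. Put $\ago=\XX\otimes\mathbb{R}=X_*(A)\otimes\mathbb{R}$, with the scalar product induced by a rational invariant one on $X_*(T)\otimes\mathbb{R}$. By ellipticity these objects are the same for $M$ and $M'$. The torus $J$ is also the same.

The Kottwitz homomorphism, normalized by $\eps^\lambda\mapsto\lambda$, identifies the component group of $J(F)$ with the group $\pi$ of inertia coinvariants of $X_*(J)$. It induces an isomorphism $J(F)_\tau\simeq\pi_\tau$ on $\tau$-coinvariants. The lattice $X_*(J)$ is identified with $X_*(T)$ up to $W^{M'}$, so each $\kappa\in sZ$ is a $\tau$-invariant character of $\pi$. We call the natural surjection $\pi\to\XX$ the \emph{degree}, and a superscript $1$ denotes the part of degree zero. Thus $sZ$ is the set of characters of $\pi$ that agree with $s$ on $\pi^1$.

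By ellipticity, $s$ has finite order on $\pi^1$. Choose a $\tau$-stable subgroup of finite index in the group of $F$-rational cocharacters of $J$ of degree zero, on which $s$ is trivial. Let $\Lambda$ be its image under $\lambda\mapsto\eps^\lambda$. A subscript $s$ denotes the $s$-isotypic part under the finite group $\pi^1/\Lambda$. This part does not change when $\Lambda$ is shrunk.

For $g\in(J(F)\backslash G(F))^\tau$, let $\inv(g)\in\pi_\tau$ be the class of $g\tau(g)^{-1}$. The measure $dg$ is the quotient measure on each $G(F_0)$-orbit. Here $G_x^\tau$ and the kernel of $J(F_0)\to\pi$ have volume $1$.
\end{paragr}

\begin{paragr}[Weights.] --- \label{S:weights}
The element $\eps^\lambda$ acts on the apartment by translation by $-\lambda$. Let $P$ be a rational parabolic subgroup with Levi factor $M$, and $N$ the unipotent radical of a Borel subgroup between $T$ and $P$. For $g\in N(F)wI$ with $w\in\widetilde W$, let $H_P(gx)$ be the projection of $wx$ to $\ago$. The polytope $\Pi(gx)$ is the convex hull of the points $-H_P(gx)$, and $v^G_M(gx)$ is its volume. An element of $J(F)$ translates $\Pi(gx)$ by its degree.

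The condition $\xi\in\Pi(gx)$ consists of one inequality $\langle\varpi_Q,\xi+wx\rangle\le0$ for each maximal rational parabolic subgroup $Q\supset M$. Here $\varpi_Q$ is a nonzero dominant rational character of $Q$, and $w\in\widetilde W$ depends on $g$ and $Q$. The \emph{walls} are the hyperplanes $\langle\varpi_Q,\xi+wx\rangle=0$, for all $Q$ and $w$. They form a locally finite family. The pair $(x,\xi)$ is \emph{generic} if it lies on no wall.
\end{paragr}

\section{Truncated affine Springer fibers}\label{sec:local}

\begin{paragr}[Springer operators.] --- \label{S:springer}
The scheme $X$ is locally of finite type, and of finite type modulo $\Lambda\cdot\eps^{X_*(A)}$ \cite{KL}. The image of $\Ad(g^{-1})\gamma$ in $\tgo$ takes finitely many values on $X$. This gives the grading by $\tgo(k)$.

Let $X_x$ be the image of $X$ in $G(F)/G_x$. The map $X\to X_x$ is a base change of the Grothendieck resolution of $[\bar\ggo_x/\bar G_x]$. Hence $W_x$ acts on the direct image of $\Ql$, and so on $H_c^\bullet(\Xc)$ and on $H^\bullet_c(\Xc^{x,\xi})$. Together with right translations by the normalizer of $I$, these actions generate an action of $\widetilde W$ on $H^\bullet_c(\Xc)$ \cite{Lu,Y1}. It commutes with $\pi$ and $R$. We normalize it so that, in the case of regular semisimple reduction, $w$ acts by pull-back along right translation by $w$.
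\end{paragr}

\begin{paragr}[Retractions.] ---
Let $x$ be a rational point of the open alcove, and write $\Pi(y)=\Pi(gx)$ for $y=gI$. For $0\neq\lambda\in X_*(A)$, let $X^\lambda$ be the fixed locus and put $r_\lambda(y)=\lim_{t\to0}\lambda(t)y$. We use three standard facts.
\begin{itemize}
\item[(a)] The polytope $\Pi(y)$ can only shrink under specialization.
\item[(b)] The polytope $\Pi(r_\lambda y)$ is the face of $\Pi(y)$ on which $(\lambda,\cdot)$ is maximal. The map $r_\lambda$ is a morphism on any subvariety on which this maximum is constant.
\item[(c)] Over each connected component of $X^\lambda$, the map $r_\lambda$ is an iterated affine space bundle. Its relative dimension is $d=\frac12\val(D^G(\gamma)/D^L(\gamma))$, where $L$ is the centralizer of $\lambda$.
\end{itemize}
The first two hold because $\Pi(y)$ is the moment polytope of $\overline{Ay}$ for the ample $\mathbb{Q}$-line bundle attached to $x$. For the third, filter the unipotent radical attached to $\lambda$ by the weights of $\lambda$, as in \cite[\S5]{KL}. Each step is a torsor under the kernel of $\ad\gamma$ on the quotient of a weight space by a lattice. The dimension of this kernel is the valuation of the determinant of $\ad\gamma$ on the weight space.

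For $\zeta\in\ago$ put
\[
X^0(\lambda,\zeta)=\{y\in X^\lambda\mid\zeta\in\Pi(y)\},\qquad X^+(\lambda,\zeta)=r_\lambda^{-1}X^0(\lambda,\zeta).
\]
By (a), the first set is open in $X^\lambda$. We abbreviate $H^\bullet_c([\Lambda A\backslash U])$ to $H_c[U]$. The next lemma is the argument of Atiyah--Bott and Kirwan \cite{Ki}, run in Borel--Moore homology.

\begin{lemma}\label{lem:AB}
Let $U\subset X$ be open, stable under $J(F)^1$, and of finite type modulo $\Lambda$. Suppose that $X^+=X^+(\lambda,\zeta)$ is a closed subset of $U$. Then the sequence
\[
0\to H_c[U-X^+]\to H_c[U]\to H_c[X^0]\langle d\rangle\to0
\]
is exact, and $R_+H_c[X^0]=H_c[X^0]$.
\end{lemma}

\begin{proof}
By (c), $H_c[X^+]=H_c[X^0]\langle d\rangle$. Pass to the graded duals, which are equivariant Borel--Moore homology groups. The torus $\lambda(\mathbb{G}_m)$ acts trivially on $X^0$. So the classes $c_1(\chi)\in R_+$, for $\chi\in X^*(A)$ with $\langle\chi,\lambda\rangle\neq0$, act injectively on $H_c[X^0]^\vee$. This gives the last assertion.

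It also shows that the injectivity of $H_c[X^+]^\vee\to H_c[U]^\vee$ may be checked after inverting these classes. By the localization theorem, the map then becomes $H_c[X^0]^\vee\to H_c[U\cap X^\lambda]^\vee$. This is injective because $X^0$ is open and closed in $U\cap X^\lambda$.
\end{proof}

\begin{proposition}\label{prop:HN}
For $(x,\xi)$ generic, $H^\bullet_c(\Xc^{x,\xi})_s$ is finite-dimensional, and its dimension does not depend on $(x,\xi)$. It maps onto $H^\bullet_c(\Xc)_s/R^n_+H^\bullet_c(\Xc)_s$ for every $n$.
\end{proposition}

\begin{proof}
The truncation is locally constant off the walls. So we may take $x$ and $\xi$ rational, with $x$ in the open alcove. The stack $\Xc^{x,\xi}$ is of finite type. Its points have polytopes with nonempty interior, hence finite stabilizers by (b). So its cohomology is finite-dimensional.

For $y\in X$, let $\xi-\beta(y)$ be the point of $\Pi(y)$ nearest to $\xi$. Let $\beta\neq0$ be a value of this function, and $\lambda\in X_*(A)$ a positive multiple of $\beta$. By (b), the locus $\beta(y)=\beta$ is $X^+(\lambda,\xi-\beta)$. There are finitely many polytopes up to translation by $X_*(A)$, so each ball contains finitely many values. By (a), the set $|\beta(y)|\le e$ is open. By uniqueness of the nearest point, each stratum with $|\beta|=e$ is closed in it. Add the strata one at a time and apply Lemma~\ref{lem:AB}. The cokernel $N$ of $H^\bullet_c(\Xc^{x,\xi})\to H^\bullet_c(\Xc)$ then satisfies $R_+N=N$. This is the asserted surjectivity.

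Finally, let $z_0=(x_0,\xi_0)$ be a rational point lying on exactly one wall, with $x_0$ in the open alcove. Let $z_+$ and $z_-$ be nearby points on either side. Only inequalities attached to one pair of opposite parabolic subgroups can be equalities at $z_0$. Let $\pm\lambda$ define these subgroups. Then the complements of the truncations at $z_\pm$ in the truncation at $z_0$ are $X^+(\lambda,\xi_0)$ and $X^+(-\lambda,\xi_0)$. They have the same $X^0$ and the same $d$. So Lemma~\ref{lem:AB} gives equal dimensions at $z_+$ and $z_-$ in each degree. Any two chambers are joined by a sequence of such crossings.
\end{proof}
\end{paragr}

\begin{paragr}[Local constancy.] --- \label{S:constancy}
There is an integer $N>\val D^G(b)$ with the following property. For every $m$ and every $b'\in\cgo_{M'}(\Fm[[\eps]])$ congruent to $b$ modulo $\eps^N$, all the above objects for $b$ and $b'$ are isomorphic over $\Fm$.

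Indeed, apply \cite[Proposition 3.5.1]{N} and \cite[\S18.7]{CL2}. After conjugation by an element of $M(\Fm[[\eps]])$, the element $\gamma'$ attached to $b'$ is close to $\gamma$, commutes with it, and has the same affine Springer fiber in the Grassmannian. That fiber is of finite type modulo $J(F)$, which fixes $\gamma'-\gamma$. So for $N$ large, $\Ad(g^{-1})(\gamma'-\gamma)\in\eps^2\ggo(\oc)$ at all its points. Hence $X$ and the maps $X_x\to[\bar\ggo_x/\bar G_x]$ are unchanged. We fix an $N$ that works for $G$ and for all elliptic $G_\kappa$.
\end{paragr}

\section{The Hitchin fibration}\label{sec:hitchin}

\begin{paragr}[The curve.] ---
Let $n$ be a common multiple, prime to $p$, of the orders of $\tau$ and $\tau'$ on $X_*(T)$. Choose a smooth projective geometrically connected curve $C$ over $\Fq$, rational points $v\neq\infty$, and an \'etale $\mathbb{Z}/n$-torsor with Frobenius $1$ at $v$ and $0$ at $\infty$. For instance, take a quotient of the Lang covering of a suitable abelian variety, and restrict it to a curve through all the rational points \cite{P}. The conditions at $v$ and $\infty$ force the torsor to be geometrically connected. Twisting the split forms by it extends $G$, $M$, $M'$ and the $G_\kappa$ to quasi-split group schemes on $C$. They are split at $\infty$, and are the given groups at $v$.

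Let $\Dc=\oc_C(2D')$, where $D'$ is effective, of large degree, and disjoint from $v$ and $\infty$. Fix an isomorphism
\[
\Dc\simeq\Omega^1_C(v+E),
\]
where $E$ is a nonzero effective divisor not containing $v$.

For each of our groups $H$, let $\Ac_H$ be the space of sections $a$ of $\cgo_H$ twisted by $\Dc$, together with a $G$-regular point of $\tgo$ above $a(\infty)$. It is a closed subscheme of $\Ac_G$ \cite[\S6.3]{N}. Let $\Mc_H\to\Ac_H$ be the Hitchin fibration; its source is smooth \cite[\S4.14]{N}. A point $a$ defines a torus over $k(C)$, again denoted by $J$. It is \emph{elliptic} in $H$ if the maximal split subtorus of $J$ is central in $H$. These points form an open subset $\Ac_H^\el$.
\end{paragr}

\begin{paragr}[The characteristic $a$.] --- \label{S:a}
On $\cgo_{M'}$ the divisor of $D^G$ is $\mathfrak{D}^{M'}+2\mathfrak{R}$, where $\mathfrak{D}^{M'}$ is the discriminant divisor of $M'$. The divisor $\mathfrak{D}^{M'}+\mathfrak{R}$ is reduced.

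\begin{lemma}
For every large $m$ there is $a\in\Ac_{M'}(\Fm)$ with the following properties:
\begin{enumerate}
\item $a\equiv b$ modulo $\eps^N$ at $v$;
\item $D^G(a)$ is invertible along $E$;
\item $a^*(\mathfrak{D}^{M'}+\mathfrak{R})$ is reduced outside $v$.
\end{enumerate}
Such a point is elliptic in $M'$, hence in $M$.
\end{lemma}

\begin{proof}
The conditions define an open subset of an affine space over $\Fq$. It is nonempty for $\deg\Dc$ large, by the Bertini argument of \cite[\S\S4.7, 8.6]{N}. So it has points over all large extensions.

Suppose that the monodromy of $J$ fixes a cocharacter $\lambda$ that is not central in $M'$. The product of the roots of $M'$ that are positive on $\lambda$ is then a section of a positive power of $\Dc$. Its square divides $D^{M'}(a)$. Its order at $v$ is bounded independently of $\Dc$, so it vanishes somewhere else. This contradicts~3.
\end{proof}

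Until \S\ref{S:conclusion} we fix $m$ and $a$, and we work over $\Fm$. In $\Wc^G$ we replace $\tau$ by $\tau^m$. By \S\ref{S:constancy} we may suppose that $a$ equals $b$ at $v$.

A \emph{node} is a point $c\neq v$ of $a^*\mathfrak{R}$. At a node, $a$ lifts to $\tgo(\oc_c)$, and exactly one positive root $\alpha_c$ vanishes on the lift, to order one. Let $\Sigma'$ be the set of nodes for which $\alpha_c$ is a root of $M$, and $\Sigma$ the set of the other nodes.

From now on $(H,M_H,s_H)$ denotes either $(G,M,s)$, or $(G_\kappa,M',1)$ with $\kappa$ elliptic. Let $\Sigma_H\subset\Sigma$ and $\Sigma'_H\subset\Sigma'$ be the subsets where $\alpha_c$ is a root of $H$. Note that $\Sigma'_{G_\kappa}$ is empty. Let $2d_\kappa$ be the degree of the divisor of $D^G(a)/D^{G_\kappa}(a)$. Then
\begin{equation}\label{eq:d}
d_\kappa=r_\kappa+|\Sigma'|+|\Sigma-\Sigma_{G_\kappa}|.
\end{equation}
\end{paragr}

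\begin{paragr}[Quoted results.] --- \label{S:quoted}
We use the Kostant section of $M_H$ as the base point of the fiber $\Mc_{H,a}$. A point of this fiber is then represented by a family $(g_c)_{c\in C(k)}$ of points of the affine Springer fibers in the Grassmannians.

\begin{theorem}[{\cite[Th\'eor\`eme 6.2.2]{CL1} in the split case, \cite{HD} in general}]\label{thm:proper}
For $\xi$ in general position, the $\xi$-stable locus $\Mc_H^\xi$ is an open substack of $\Mc_H$ over a neighbourhood of $a$. It contains the elliptic part, is Deligne--Mumford, and is proper over the base. The point $(g_c)$ of $\Mc_{H,a}$ belongs to it if and only if $\xi\in\sum_c\Pi(g_c\cdot0)$.
\end{theorem}

We choose $\xi$ so that $(0,\xi)$ is also generic.

The Picard stack of regular centralizers acts on $\Mc_H$. In particular $X_*(T)$ acts, by modification by $\eps^\lambda$ at $\infty$. On global objects, a subscript $\kappa$ denotes a generalized eigenspace for this action. The component groups of the Picard stack are quotients of $X_*(T)$. At a point of $\Ac_{G_\kappa}$, the element $\kappa$ is a character of the component group, and it restricts to each $J(F_c)$ as in \S\ref{S:torus} \cite[\S\S4.10, 5.5]{N}.

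Let $K_H$ be the direct image of $\Ql$ on $\Ac^\el_H$, viewed as a complex on $\Ac_G^\el$. The Picard stack acts on its perverse cohomology through the component groups.

\begin{theorem}[{Ng\^o, \cite[\S\S6.3--6.4]{N}}]\label{thm:ngo}
Let $\kappa\in sZ$, and restrict to a neighbourhood of $a$. Then $\pH^\bullet(K_G)_\kappa$ is supported on $\Ac_{G_\kappa}$, so it vanishes unless $\kappa$ is elliptic. For $\kappa$ elliptic, it has in each degree the same semisimplification over $\Fm$ as $\pH^\bullet(K_{G_\kappa})_1\langle d_\kappa\rangle$.
\end{theorem}

Finally we use the \emph{product formula} \cite[\S4.15]{N}, \cite[Theorem 4.3.8]{BC}. Form the product of the local affine Springer fibers with the global Picard stack, and divide by the local Picard groups. Gluing is a universal homeomorphism from this quotient onto $\Mc_{H,a}$.
\end{paragr}

\section{The residue morphism}\label{sec:residue}

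\begin{paragr}[Two morphisms on the base.] ---
Give $C^\Sigma$ the $\Fm$-structure for which Frobenius permutes the factors as it permutes $\Sigma$. Let $S$ be an \'etale neighbourhood of the rational point $o=(a,(c)_{c\in\Sigma})$ of $\Ac_G\times C^\Sigma$. We shrink it when needed, and write its points as $(a',(c'))$. Trivialize $\Dc$ near $\Sigma$ over $\Fm$. The square of $\alpha_c$ is a function on an \'etale neighbourhood of $a(c)$ in $\cgo_G$. Put
\[
\psi:S\to\mathbb{A}^1,\qquad\psi=\sum_{c\in\Sigma}\alpha_c^2\big(a'(c')\big).
\]

The map $\cgo_M\to\cgo_G$ is \'etale along $a(E)$. So $a'|_E$ has a unique lift $a'_M$ to $\cgo_M$ near the given lift of $a$. For $\chi\in X^*(M)^\tau$, we get a section $d\chi(a'_M)$ of $\Omega^1_C(v+E)|_E$. Define
\[
\rho:S\to\XX\otimes\mathbb{A}^1,\qquad\langle\chi,\rho\rangle=\operatorname{Res}_E d\chi(a'_M)-\operatorname{Res}_E d\chi(a_M),
\]
where $\operatorname{Res}_E$ is the sum of the residues at the points of $E$.

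For each maximal proper rational Levi subgroup $L\supset M$, let $\chi_L$ be a generator of $X^*(L)^\tau$. Since $m$ is large, there is $\eta\in\XX\otimes\Fm$ with $\langle\chi_L,\eta\rangle\neq0$ for all $L$. Let $S_1\subset S$ be defined by
\[
\psi=0,\qquad a'(v)=a(v),\qquad\rho\in\mathbb{A}^1\eta.
\]
We view $\rho$ as a function on $S_1$, and let $S_1^*$ be the locus $\rho\neq0$.

\begin{lemma}\label{lem:elliptic}
The scheme $S_1^*$ lies over $\Ac_G^\el$.
\end{lemma}

\begin{proof}
Near $a$, the monodromy group of $a'$ contains that of $a$ \cite[\S5.4]{N}. If $a'$ is not elliptic, its monodromy therefore fixes a nonzero element of $X_*(A)$. So $a'$ comes from a point $a'_L\in\Ac_L$, for some $L$ as above. Then $d\chi_L(a'_L)-d\chi_L(a_L)$ is a global section of $\Omega^1_C(v+E)$. The map $\cgo_L\to\cgo_G$ is finite, so near $o$ the condition $a'(v)=a(v)$ forces $a'_L(v)=a_L(v)$. The section thus has no residue at $v$. The residue theorem gives $\langle\chi_L,\rho\rangle=0$, and hence $\rho=0$.
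\end{proof}
\end{paragr}

\begin{paragr}[The functor $\Phi$.] ---
Let $K$ be a complex on $\Ac_G^\el$, with pull-back $K_S$ to the elliptic part of $S$. By Lemma~\ref{lem:elliptic} we may put
\[
\Phi(K)=H^\bullet\Big(\Psi_\rho\big((\phi_\psi K_S)|_{S_1^*}\big)\Big)_o ,
\]
where $\phi$ denotes vanishing cycles and $\Psi$ nearby cycles. We fix lifts of Frobenius to the Galois groups of the two traits involved. Then Frobenius acts on $\Phi(K)$ whenever $K$ is defined over $\Fm$. If $M=G$, there is neither $\psi$ nor $\rho$, and $\Phi(K)$ is simply the stalk at $a$.
\end{paragr}

\begin{paragr}[Smoothness.] --- \label{S:smooth}
Put $\Mc_{H,S}=\Mc_H\times_{\Ac_G}S$. Evaluating the Higgs field at the points $c'$ defines a morphism
\[
e:\Mc_{H,S}\to\Vc_H=\prod_{c\in\Sigma_H}[\mathfrak{sl}_2/\mathrm{PGL}_2]\times\prod_{c\in\Sigma-\Sigma_H}\mathbb{A}^1
\]
as follows. Let $c\in\Sigma_H$. \'Etale locally near $a(c)$, the stack $[\hgo/H]$ coincides with its analogue for the Levi subgroup with roots $\pm\alpha_c$. We project to the adjoint group of this Levi subgroup. For $c\notin\Sigma_H$ we take the function $\alpha_c$. There is no ambiguity of sign, because $W^{M'}$ and $\tau'$ preserve the positive roots outside $M$. So $e$ is defined over $\Fm$, with Frobenius permuting the factors of $\Vc_H$.

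On $\Mc_{H,S}$ we have $\psi=Q_H\circ e$, where $Q_H$ is a nondegenerate quadratic form. Its vanishing cycles are concentrated at the origin, where they form a graded space $\VV_H$ of dimension one \cite[Expos\'e XV]{SGA}. The form $Q_G$ is the orthogonal sum of $Q_H$ and a split form of rank $2|\Sigma-\Sigma_H|$. Hence, as Galois modules,
\begin{equation}\label{eq:V}
\VV_G\simeq\VV_H\langle|\Sigma-\Sigma_H|\rangle .
\end{equation}

Let $\mathrm{ev}:\Mc_{H,S}\to[\hgo/H]$ be evaluation at $v$.

\begin{proposition}\label{prop:smooth}
\begin{enumerate}
\item The morphism $(\mathrm{ev},e)$ is smooth at every point over $o$.
\item The morphism $(\mathrm{ev},e,\rho)$ is smooth at every $\xi$-stable point over $o$ at which $e$ vanishes.
\end{enumerate}
\end{proposition}

\begin{proof}
Sources and targets are smooth, so it suffices to prove surjectivity on tangent spaces. Let $(\Ec,\theta)$ be a Higgs bundle over $a$. The tangent space of $\Mc_H$ at this point is $H^1(C,\mathcal{K})$, where
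\[
\mathcal{K}=[\ad\Ec\xrightarrow{\ \ad\theta\ }\ad\Ec\otimes\Dc].
\]
Fix a nondegenerate invariant form on $\hgo$. For $c\in\Sigma_H$, let $\mathfrak{s}_c\simeq\mathfrak{sl}_2$ be the derived algebra of the centralizer of the semisimple part of $\theta(c)$.

A linear form on the tangent space of the target has the following components:
\begin{itemize}
\item an element $u_v\in(\ad\Ec)_v$ commuting with $\theta(v)$;
\item elements $u_c\in\mathfrak{s}_c$ commuting with $\theta(c)$, for $c\in\Sigma_H$;
\item scalars $u_c$, for $c\in\Sigma-\Sigma_H$;
\item an element $\chi\in X^*(M)^\tau\otimes k$, which is $0$ in case~1.
\end{itemize}
Along $E$ the Higgs bundle is reduced to $M_H$. There $d\chi$ is the pairing with a section $u_E$ of $\ad\Ec|_E$ that commutes with $\theta$. We have $u_E=0$ if and only if $\chi=0$.

Suppose that the linear form vanishes on the image of the tangent map. We must show that it is zero. Moving the point $c'$ shows that $u_c=0$ for $c\notin\Sigma_H$, because $\alpha_c$ has a simple zero.

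Put $\Delta=v+E+\sum_{c\in\Sigma_H}c$. The remaining components define a linear form on $H^1(\mathcal{K}|_\Delta)$ that vanishes on the image of $H^1(C,\mathcal{K})$. So it comes from a linear form on $H^2(C,\mathcal{K}(-\Delta))$. Now $\Omega^1_C\otimes\Dc^{-1}(\Delta)=\oc_C(\Sigma_H)$. By Serre duality there is a section
\[
u\in H^0(C,\ad\Ec(\Sigma_H)),\qquad[u,\theta]=0,
\]
with value $u_v$ at $v$, restriction $u_E$ to $E$, and polar part $u_c$ at each $c\in\Sigma_H$.

Let $c\in\Sigma_H$, and suppose first that $\theta(c)$ is semisimple. In a suitable trivialization, $\theta\in\tgo(\oc_c)$. Then $u\in\tgo(F_c)$, so $u_c$ is a multiple of $\alpha_c^\vee$. Moving $c'$ gives $u_c=0$, again because $\alpha_c$ has a simple zero.

Suppose next that $\theta(c)$ is not semisimple. Then $u_c$ commutes with a nonzero nilpotent element of $\mathfrak{s}_c$, so it is nilpotent. The torus $J$ is split at $c$, so $u$ is conjugate to an element of $\tgo(F_c)$. The product of this element with a uniformizer is topologically nilpotent, so the element lies in $\tgo(\oc_c)$. In both situations the characteristic of $u$ has no pole at $c$.

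The characteristic of $u$ is therefore a global section of the untwisted space $\cgo_H$. It becomes constant on the $\mathbb{Z}/n$-cover of $C$. In case~1 it vanishes along $E$, so $u$ is nilpotent. But $u$ is generically semisimple, since it commutes with $\theta$. Hence $u=0$.

In case~2 all the $\theta(c)$ are semisimple, so $u$ has no pole. It is then an infinitesimal automorphism of $(\Ec,\theta)$. It vanishes because $\Mc_H^\xi$ is Deligne--Mumford.
\end{proof}

By properness, we may shrink $S$ so that assertion~1 holds on the whole $\xi$-stable locus over $S$, and assertion~2 on the part of this locus where $e$ vanishes. In particular, assertion~1 holds on the elliptic part.
\end{paragr}

\section{Ng\^o's theorem at Iwahori level}\label{sec:iwahori}

\begin{paragr}
Let $\widetilde\Mc_H$ be the pull-back of the Grothendieck resolution under evaluation at $v$. It classifies Higgs bundles with Iwahori level at $v$. Let $\widetilde K_H$ be the direct image of $\Ql$ from $\widetilde\Mc_H$ to the elliptic locus. Mapping $\widetilde\Mc_H$ to the stacks with parahoric level at $v$ defines Springer operators on $\widetilde K_H$, as in \S\ref{S:springer} (see \cite{Y1}). They commute with the modifications at $\infty$.

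Let $\widehat K_H$ be the direct image of $\Ql$ on $\widehat\Ac_H=\Ac_H^\el\times_{\cgo_H}\tgo$, where the fiber product is formed by evaluation at $v$. Then $\widetilde K_H$ is the direct image of $\widehat K_H$ under a finite map. This grades $\Phi(\widetilde K_H)$ by $\tgo(k)$, and makes it a $\Wc^H$-module in each degree. For split $G$, the identity of perverse sheaves in the next proof is due to Yun \cite{Y2}, on the locus where Ng\^o's codimension estimate holds.

\begin{proposition}\label{prop:iwahori}
If $\kappa\in sZ$ is not elliptic, then $\Phi(\widetilde K_G)_\kappa=0$. If it is elliptic, then in each degree
\[
\Phi(\widetilde K_G)_\kappa\sim\Ind_{\Wc^{G_\kappa}}^{\Wc^G}\big(\kappa^{-1}\otimes\Phi(\widetilde K_{G_\kappa})_1\big)\langle d_\kappa\rangle ,
\]
and the Springer operators of $X_*(T)$ are unipotent on $\Phi(\widetilde K_{G_\kappa})_1$.
\end{proposition}

\begin{proof}
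We work over the elliptic part of the image of $S$. By Proposition~\ref{prop:smooth}, $\widetilde\Mc_H$ is smooth over $\tgo$. So $\widehat K_H$ has no vanishing cycles for the function defined by any root of $G$. By the decomposition theorem, $\widehat K_H$ is, over $k$, a sum of shifted simple perverse sheaves. None of them can be supported on a root hyperplane. Thus $\pH^\bullet(\widehat K_H)$ is the intermediate extension of its restriction to the open set where $a'(v)$ is $G$-regular.

On this open set, $\widehat K_H$ is the pull-back of $K_H$ to the $W^H$-torsor $\widehat\Ac_H$. The group $W^H$ acts through the torsor. The Springer operator of $\lambda\in X_*(T)$ is pull-back along modification by $\eps^\lambda$ at $v$. Over $\Ac_{G_\kappa}$, the torsor $\widehat\Ac_G$ is induced from $\widehat\Ac_{G_\kappa}$. At a point of $\widehat\Ac_{G_\kappa}$, the character $\kappa$ takes the value $\kappa(\lambda)$ on this modification. So at such a point the operator acts by $\kappa(\lambda)^{-1}$ on $\pH^\bullet(\widehat K_G)_\kappa$, and trivially on $\pH^\bullet(\widehat K_{G_\kappa})_1$.

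Now apply Theorem~\ref{thm:ngo} and take intermediate extensions. We find that $\pH^\bullet(\widehat K_G)_\kappa$ vanishes unless $\kappa$ is elliptic. For $\kappa$ elliptic,
\[
\pH^\bullet(\widehat K_G)_\kappa\quad\text{and}\quad\Ind\big(\kappa^{-1}\otimes\pH^\bullet(\widehat K_{G_\kappa})_1\big)\langle d_\kappa\rangle
\]
have $\Wc^G$-stable filtrations with the same graded pieces, up to order. These filtrations, and the perverse filtrations of the complexes $\widehat K_H$, split once Frobenius and the group actions are forgotten. So all the connecting maps obtained by applying $\Phi$ vanish. The proposition follows.
\end{proof}
\end{paragr}

\section{The special fiber}\label{sec:fiber}

\begin{paragr}
Let $\Nc\subset\widetilde\Mc_H\times_{\Ac_G}S_1$ be the closed substack on which $e$ vanishes. Its fiber $\Nc_o$ classifies the Higgs bundles over $a$, with Iwahori level at $v$, that are semisimple at the points of $\Sigma_H$.

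The marked point of $\tgo$ reduces the fiber of $\Ec$ at $\infty$ to $T$. So each $\chi\in X^*(M)^\tau$ defines a line bundle on $\Nc$. The Chern classes of these bundles make $R$ act on cohomology.

In the next two propositions, $X$, $\Xc$ and $\HH$ refer to $(H,M_H,s_H)$. On global objects, the subscript $s_H$ refers to the action of the part of degree zero of $X_*(T)$.

\begin{proposition}\label{prop:fiber}
There is an abelian variety $\Ab$ over $\Fm$, independent of $H$ up to isogeny, and an isomorphism
\[
H^\bullet_c(\Nc_o)_{s_H}\simeq H^\bullet_c(\Xc)_{s_H}\otimes H^\bullet(\Ab)\langle|\Sigma'_H|\rangle .
\]
It commutes with $\Wc^H$, $J(F_v)$, $R$ and the grading by $\tgo(k)$. It is compatible with a similar isomorphism for $\Nc_o^\xi$ and $\Xc^{0,\xi}$.
\end{proposition}

\begin{proof}
\emph{The local factors.} Put $V=\{v\}\cup\Sigma'_H$. At each $c\neq v$, the local factor of $\Nc_o$ is the affine Springer fiber of $M_H$. For $c\in\Sigma_H$ this holds because a Higgs field that is semisimple at $c$ can be conjugated into $\tgo(\oc_c)$. At the other points it holds because no root of $H$ outside $M_H$ vanishes. For $c\notin V$, the discriminant of $M_H$ has valuation at most one, so this factor is a single discrete orbit of $J(F_c)$.

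For $c\in\Sigma'_H$, the factor is a disjoint union of infinite chains of projective lines \cite[\S8.3]{N}. The group $\pi_0J(F_c)=X_*(T)$ permutes the lines simply transitively, and $\alpha_c^\vee$ shifts each chain by one step. Let $X'$ be the product of the parts of degree zero of these factors.

\emph{The product formula.} For $c\notin V$, let $U_c\subset J(F_c)$ be the stabilizer of the base point. For $c\in V$, let $U_c$ be a small congruence subgroup that acts trivially on the local factor. Put
\[
\Pc=J(k(C))\backslash J(\mathbb{A})/\textstyle\prod_cU_c,\qquad\Jc=J(F_v)/U_v\times\prod_{c\in\Sigma'_H}J(F_c)^1/U_c ,
\]
where $\mathbb{A}$ is the ring of adeles. These are commutative groups locally of finite type over $k$. The product formula, pulled back to Iwahori level, gives
\[
\Nc_o=[(X\times X'\times\Pc)/\Jc].
\]

The quotient of $\Pc^0$ by the image of the affine group $\Jc^0$ is an abelian variety. It is isogenous to the one attached to the N\'eron model of $J$ \cite[\S4.8]{N}, which does not depend on $H$. Since $k$ is the algebraic closure of a finite field, the largest abelian subvariety $\Ab$ of $\Pc^0$ maps onto this quotient by an isogeny \cite[Proposition 7.5.3]{N}. The map $\pi\to\pi_0(\Pc)$ is surjective, since both groups are quotients of $X_*(T)$. So $\Jc\times\Ab\to\Pc$ is surjective. If $\Gamma$ is its kernel, then
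\[
\Nc_o=[(X\times X'\times\Ab)/\Gamma].
\]

Since $a$ is elliptic in $M_H$, the identity component of $\Gamma$ is $A$. It acts trivially on $X'\times\Ab$. For the same reason $\Pc^1$ is of finite type, so its $k$-points are torsion. Let $\Lambda'$ be the analogue of $\Lambda$ at the points of $\Sigma'_H$. After shrinking both lattices, $\Lambda\Lambda'A$ is therefore a subgroup of finite index in $\Gamma$. We obtain
\[
H_c^\bullet(\Nc_o)=\big(H^\bullet_c(\Xc)\otimes H^\bullet(\Lambda'\backslash X')\otimes H^\bullet(\Ab)\big)^\Gamma .
\]
The character $s_H$ factors through $\pi_0(\Pc)$, so it is trivial on $\Gamma$. Hence the $s_H$-part is
\[
H^\bullet_c(\Xc)_{s_H}\otimes H^\bullet(\Lambda'\backslash X')_{s_H}\otimes H^\bullet(\Ab).
\]

\emph{The middle factor.} Let $c\in\Sigma'_H$. The corresponding factor of $\Lambda'\backslash X'$ is a union of cycles of lines, which $\alpha_c^\vee$ rotates. So $\alpha_c^\vee$ acts trivially on $H^0$ and $H^1$, whereas $s(\alpha_c^\vee)\neq1$. Only the top cohomology of $\Lambda'\backslash X'$ therefore contributes. The irreducible components of $\Lambda'\backslash X'$ form a torsor under the component group, and the rational Kostant point trivializes this torsor. As $s_H$ is invariant under Frobenius, the middle factor is $\Ql\langle|\Sigma'_H|\rangle$.

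\emph{Compatibilities.} Gluing exists at every parahoric level at $v$, and it commutes with the maps that define the Springer operators and the grading. On $X\times X'\times\Ab$, the polytopes away from $v$ add up to the point $0$. So the truncation of Theorem~\ref{thm:proper} is that of $\Xc^{0,\xi}$.

Finally, the line bundle attached to $\chi$ pulls back to a multiplicative line bundle on $\Ab$, whose Chern class is zero. The group $\Lambda\Lambda'A$ acts on it through the value of $\chi$ at $\infty$. This character is $\chi$ on $A$, and has finite order on the lattices. This gives the compatibility with $R$.
\end{proof}
\end{paragr}

\section{From global to local}\label{sec:end}

\begin{paragr}[Computation of $\Phi$.] ---

\begin{proposition}\label{prop:Phi}
The map $H^\bullet_c(\Xc^{0,\xi})_{s_H}\to\HH^\bullet$ is bijective. For every $\kappa'\in s_HZ$ there is an isomorphism of graded $\Wc^H$-modules
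\[
\Phi(\widetilde K_H)_{\kappa'}\simeq\HH^\bullet_{\kappa'}\otimes H^\bullet(\Ab)\otimes\VV_H\langle|\Sigma'_H|\rangle .
\]
\end{proposition}

\begin{proof}
Let $f:\Nc\to S_1$ be the projection. It is proper over $S_1^*$, by Lemma~\ref{lem:elliptic}. Put
\[
\Psi=H^\bullet\big(\Psi_\rho(Rf_*\Ql|_{S_1^*})\big)_o .
\]
Over the elliptic part of $S$, the stack $\widetilde\Mc_H$ is proper over the base, and smooth over $\Vc_H$ by assertion~1 of Proposition~\ref{prop:smooth}. Vanishing cycles commute with proper direct images and smooth pull-backs. Hence
\begin{equation}\label{eq:Phi}
\Phi(\widetilde K_H)=\Psi\otimes\VV_H .
\end{equation}
The morphism $e$ is unchanged by modifications at $\infty$ and by changes of level at $v$. So \eqref{eq:Phi} commutes with these modifications and with the Springer operators.

Let $U\subset\Nc$ be a quasi-compact open substack containing $\Nc^\xi$. It coincides with $\Nc$ over $S_1^*$. The natural map from the stalk of $R(f|_U)_!\Ql$ at $o$ to its nearby cycles is therefore a map $H^\bullet_c(U_o)\to\Psi$. In the limit we obtain
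\[
\mathrm{sp}:H^\bullet_c(\Nc_o)\to\Psi .
\]
By naturality, $\mathrm{sp}$ commutes with Frobenius, with $R$, with the grading and with the modifications at $\infty$. It also commutes with the Springer operators, because we may use open substacks pulled back from any given parahoric level.

By assertion~2 of Proposition~\ref{prop:smooth}, the locus $e=0$ in the $\xi$-stable part of $\widetilde\Mc_H\times_{\Ac_G}S$ is smooth over $\tgo\times(\XX\otimes\mathbb{A}^1)$. The stack $\Nc^\xi$ is the inverse image of the product of a finite subset of $\tgo$ with the line $\mathbb{A}^1\eta$. So $\rho$ is smooth on $\Nc^\xi$. Moreover $\Nc^\xi$ is proper over $S_1$. Hence the composite
\begin{equation}\label{eq:sp}
H^\bullet(\Nc_o^\xi)\to H^\bullet_c(\Nc_o)\xrightarrow{\ \mathrm{sp}\ }\Psi
\end{equation}
is an isomorphism.

The graded space $\Psi$ is finite-dimensional, so a power of $R_+$ kills it. Put $\mathbb{E}=H^\bullet(\Ab)\langle|\Sigma'_H|\rangle$. By Proposition~\ref{prop:fiber}, the $s_H$-part of \eqref{eq:sp} factors as
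\[
H^\bullet_c(\Xc^{0,\xi})_{s_H}\otimes\mathbb{E}\to\HH^\bullet\otimes\mathbb{E}\to\Psi_{s_H}.
\]
The first map is surjective by Proposition~\ref{prop:HN}. So both maps are bijective.

Both $J(F_v)$ and the modifications at $\infty$ act on $H^\bullet_c(\Nc_o)$ through surjections onto $\pi_0(\Pc)$, and $\kappa'$ is a character of that group. So the second map matches the $\kappa'$-parts. We conclude by \eqref{eq:Phi}.
\end{proof}
\end{paragr}

\begin{paragr}[Proof of Theorem~\ref{thm:coh}.] --- \label{S:conclusion}
The map in assertion~1 is bijective for one generic pair, by Proposition~\ref{prop:Phi}. It is then bijective for all generic pairs, by Proposition~\ref{prop:HN}. The vanishing for non-elliptic $\kappa$, and the unipotence in assertion~2, follow from Propositions~\ref{prop:iwahori} and~\ref{prop:Phi}.

For $\kappa$ elliptic, the same two propositions give, in each degree,
\[
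\HH^\bullet_\kappa\otimes H^\bullet(\Ab)\otimes\VV_G\langle|\Sigma'|\rangle\ \sim\ \Ind\big(\kappa^{-1}\otimes\St^\bullet(G_\kappa)\big)\otimes H^\bullet(\Ab)\otimes\VV_{G_\kappa}\langle d_\kappa\rangle .
\]
Cancel the one-dimensional factors using \eqref{eq:d} and \eqref{eq:V}. Then cancel $H^\bullet(\Ab)$ by induction on the degree, which is possible because $H^0(\Ab)=\Ql$. This proves assertion~2 with $\tau^m$ in place of $\tau$, for every large $m$.

Let $w\in\widetilde W$, and let $\varphi$ be a function on $\tgo(k)$, acting through the grading. The traces of $\varphi w\tau^m$ on the two sides of assertion~2 agree for all large $m$. As functions of $m\in\mathbb{Z}$, they satisfy a common linear recurrence with nonzero characteristic roots. So they agree for all $m$. The two modules have the same character, and hence the same semisimplification. \qed
\end{paragr}

\begin{paragr}[The non-standard variant.] ---
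Let $G_1$ and $G_2$ be as in \S\ref{S:statement}. Suppose that they are paired, in the sense of \cite[\S1.12]{N}, by an isogeny of root data that commutes with $\tau$ and is invertible at $p$. This identifies their Weyl groups and their Cartan algebras. Let $M_1$ and $M_2$ be corresponding Levi subgroups. Let $\St^\bullet(G_j)$ be formed with $M'=M_j$ and a common characteristic $b$.

\begin{theorem}\label{thm:ns}
For every $i$, we have $\St^i(G_1)\sim\St^i(G_2)$ as graded representations of $W\rtimes\tau^{\mathbb{Z}}$.
\end{theorem}

\begin{proof}
The two groups have the same Hitchin base. We use the same point $a$ and the same functor $\Phi$ for both. Corresponding roots differ by factors in $\mathbb{F}_p^\times$, which we absorb by rescaling $e$. So the spaces $\VV$ agree. The two tori $J$ are isogenous, and hence so are the two varieties $\Ab$. By \cite[\S8.8]{N}, $\pH^\bullet(K_{G_1})_1$ and $\pH^\bullet(K_{G_2})_1$ have the same semisimplification in each degree. Using this in place of Theorem~\ref{thm:ngo}, the proof of Proposition~\ref{prop:iwahori} gives $\Phi(\widetilde K_{G_1})_1\sim\Phi(\widetilde K_{G_2})_1$. We conclude as in \S\ref{S:conclusion}.
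\end{proof}
\end{paragr}

\section{A Frobenius trace computation}\label{sec:trace}

\begin{paragr}
The following count is a variant of those of \cite[\S15]{GKM} and \cite[\S18]{CL2}. Put $c_M=|A(\Fq)|\vol(\ago/\XX)$.

\begin{proposition}\label{prop:trace}
For $\delta=(x,\sigma,\varphi)$,
\[
J^{G,s}_M(b,\delta)=c_M\,|D^G(b)|^{1/2}\,\tr(\varphi\sigma^{-1},\HH^\bullet).
\]
\end{proposition}

\begin{proof}
Choose $\xi$ with $(x,\xi)$ generic. For $j\in J(F)^1$, let $G(F)^{j\tau}=\{g\mid j\tau(g)=g\}$, and put
\[
n_\xi(j)=\int_{J(F_0)^1\backslash G(F)^{j\tau}}f_\delta(\Ad(g^{-1})\gamma)\,\mathbf{1}_{\Pi(gx)}(\xi)\,dg .
\]
This depends only on the class of $j$ in $\pi^1_\tau$.

Let $X^{x,\xi}\subset X$ be the truncation. Apply the Grothendieck--Lefschetz formula on the image of $\Lambda\backslash X^{x,\xi}$ in $\Lambda\backslash X_x$, and Lang's theorem in $G_x$. This gives
\[
\tr\big(\varphi\sigma^{-1}j^{-1},H_c^\bullet(\Lambda\backslash X^{x,\xi})\big)=[(\pi^1)^\tau:\Lambda^\tau]\sum_{\lambda\in\Lambda_\tau}n_\xi(\lambda j).
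\]
Average over $j\in\pi^1/\Lambda$ against $s(j)$. The fibers of $\pi^1/(1-\tau)\Lambda\to\pi^1_\tau$ have $[\pi^1:\Lambda]/[(\pi^1)^\tau:\Lambda^\tau]$ elements. Passing to the quotient by $A$ divides the trace by $|A(\Fq)|$. By assertion~1 of Theorem~\ref{thm:coh}, we obtain
\[
|A(\Fq)|\,\tr(\varphi\sigma^{-1},\HH^\bullet)=\sum_{j\in\pi^1_\tau}s(j)\,n_\xi(j).
\]

The left side does not depend on $\xi$. Let $\XX_0\subset\XX$ be the image of $J(F_0)$, and integrate over $\xi\in\ago/\XX_0$. The term $n_\xi(j)$ becomes the integral of $f_\delta(\Ad(g^{-1})\gamma)\,v_M^G(gx)$ over $J(F_0)\backslash G(F)^{j\tau}$. This domain is the fiber of $\inv$ over the class of $j$. The map $\pi^1_\tau\to\pi_\tau$ has kernel of order $[\XX:\XX_0]$, and its image contains that of $\inv$. The proposition follows.
\end{proof}
\end{paragr}

\begin{paragr}[End of the proof of Theorem~\ref{thm:num}.] ---
For $H$ as in \eqref{eq:recursion} and a datum $\delta=(0,\sigma,\varphi)$ of $H$, put
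\[
\widetilde S^H(\delta)=c_M\,|D^H(b)|^{1/2}\,\tr\big(\varphi\sigma^{-1},\St^\bullet(H)\big).
\]
Now let $\delta$ be any datum of $G$. Compute the trace in Proposition~\ref{prop:trace} by Theorem~\ref{thm:coh} and the formula for an induced character. The cosets that contribute are those in \eqref{eq:transfer}. The normal subgroup $X_*(T)$ acts unipotently on $\St^\bullet(G_\kappa)$. So the coset $u$ contributes
\[
q^{r_\kappa}\,\kappa(\lambda_u)\,\tr\big((\varphi\circ u)\sigma_u^{-1},\St^\bullet(G_\kappa)\big).
\]
Since $q^{r_\kappa}|D^G(b)|^{1/2}=|D^{G_\kappa}(b)|^{1/2}$, we obtain
\begin{equation}\label{eq:final}
J^{G,s}_M(b,\delta)=\sum_{\kappa\in sZ\text{ elliptic}}\widetilde S^{G_\kappa}(\delta^\kappa)
=\sum_{\kappa}\iota(G,G_\kappa)\,|Z\cap Z_{\widehat G_\kappa}|\,\widetilde S^{G_\kappa}(\delta^\kappa).
\end{equation}
The last sum runs over the elliptic elements of $sZ/(Z\cap Z_{\widehat G})$.

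Apply \eqref{eq:final} with $(H,M',1)$ in place of $(G,M,s)$. It shows that the numbers $|Z\cap Z_{\widehat H}|\,\widetilde S^H(\delta)$ satisfy the recursion \eqref{eq:recursion}. By induction on $\dim H$, they are equal to $S^H_{M'}(b,\delta)$. Substituting in \eqref{eq:final} gives Theorem~\ref{thm:num}. \qed
\end{paragr}

\end{document}
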